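\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\B}{\mathbb B}
\renewcommand{\P}{\mathbb P}
\newcommand{\Lc}{\mathscr L}
\newcommand{\Ec}{\mathscr E}
\newcommand{\dbar}{\overline\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\title[Prescribed eigenvalues of projective submanifolds]{Complex projective submanifolds: prescribed eigenvalues and spectral limits}
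\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Colin de Verdi\`ere showed that any finite part of the Laplace spectrum can be prescribed by choosing a Riemannian metric. We study the same problem for complex submanifolds of $\P^n$, whose metric is imposed by the embedding. For an $m$-dimensional submanifold contained in no hyperplane, Bourguignon, Li and Yau bounded the first eigenvalue by $4m(n+1)/n$. We prove that there is no constraint below this bound: for $1\leq m<n$, every finite list of numbers in $(0,4m(n+1)/n)$, with arbitrary multiplicities, is exactly the beginning of the positive spectrum of a smooth complete intersection. The interval cannot be enlarged.

The existence theorem holds in every polarized manifold. It follows from a spectral limit theorem for hypersurfaces of large degree made of several sheets joined by exponentially thin necks. As an application, we determine all possible spectra below $2m+1$ of closed embedded minimal submanifolds of dimension $2m+1$ in the sphere $\mathbb S^{2m+3}$.
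\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations}
Let $X$ be a connected compact complex manifold of dimension $n\geq2$, and let $L$ be a Hermitian holomorphic line bundle of positive curvature on $X$. We give $X$ the K\"ahler metric $g$ with form $\omega:=\frac i2\partial\dbar\phi$, where $e^{-\phi}$ is the squared norm of a local holomorphic frame of $L$. Submanifolds of $X$ always carry the induced metric. For a closed Riemannian manifold $Y$, we write
$$0=\lambda_0(Y)\leq\lambda_1(Y)\leq\lambda_2(Y)\leq\cdots$$
for the eigenvalues of $-\Delta_Y$, repeated according to multiplicity. The basic example is $\P^n$ with $L=\mathcal O(1)$ and the Fubini--Study metric. It has holomorphic sectional curvature $4$, and $\lambda_1(\P^n)=4(n+1)$.

This article deals with the following inverse problem.

\smallskip
\noindent{\bf Problem.} {\it Which finite lists of positive numbers are the first positive eigenvalues of an $m$-dimensional complex submanifold of $\P^n$?}
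\smallskip

Two lines of earlier work bear on it. One shows that spectra are flexible when the metric is free. The other shows that they are constrained when the metric is induced.

\subsection{Colin de Verdi\`ere theory}

\begin{theorem}[Colin de Verdi\`ere \cite{CdV}]
Let $Y$ be a closed connected manifold of real dimension at least $3$, and let $0<\Lambda_1\leq\cdots\leq\Lambda_k$. There is a Riemannian metric on $Y$ with $\lambda_j(Y)=\Lambda_j$ for $1\leq j\leq k$.
\end{theorem}

The list is first realized by a weighted complete graph. This graph is approximated by manifolds, and a topological stability argument makes the approximation exact. Colbois and Colin de Verdi\`ere \cite{CC} used the same scheme for small eigenvalues of hyperbolic surfaces; see also Burger \cite{Bu}.

Small eigenvalues of induced metrics appear when a submanifold degenerates to a reducible one. They have been studied by Dai--Yoshikawa \cite{DY} and by Cao \cite{Ca}, who also discusses their expected relation with a graph Laplacian. In these works the degeneration is fixed and the eigenvalues in question tend to $0$.

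\subsection{Bourguignon--Li--Yau theory}
A submanifold of $\P^n$ is {\it full} if it lies in no hyperplane.

\begin{theorem}[Bourguignon--Li--Yau \cite{BLY}]\label{T:BLY}
Every full connected compact complex submanifold $Y\subset\P^n$ of dimension $m$ satisfies $\lambda_1(Y)\leq4m(n+1)/n$.
\end{theorem}

Further restrictions on the eigenvalues of complex submanifolds are due to Ros \cite{Ro}, Cheng--Yang \cite{CY}, El Soufi--Harrell--Ilias \cite{EHI} and Hassannezhad \cite{Ha}. Less is known about the values that occur. For smooth plane curves of degree at least $2$, Ancona and Gayet \cite{AG} record that $\lambda_1$ is at most $6$ and can be arbitrarily small. For random submanifolds they obtain a lower bound which tends to $0$ with the degree.

\subsection{Main purpose of the article}
We solve the Problem for all lists lying below the bound of Theorem \ref{T:BLY}, in every dimension and codimension. To our knowledge this is new even for plane curves.

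There are three difficulties. The metric of an algebraic submanifold cannot be modified locally. The prescribed numbers are not small, so the degree must grow while the submanifold degenerates. Finally, the stability argument needs a family of smooth submanifolds with many real parameters, and general position does not keep such a family away from the discriminant.

\subsection{Statement of the main results}

\begin{theorem}[Prescription Theorem I]\label{T:main1}
Let $1\leq m<n$ and
$$0<\Lambda_1\leq\cdots\leq\Lambda_k<\frac mn\,\lambda_1(X).$$
There is a smooth connected complete intersection $Y\subset X$ of dimension $m$, cut out by sections of powers $L^D$ with $D\geq2$, such that $\lambda_j(Y)=\Lambda_j$ for $1\leq j\leq k$. If $m=n-1$, such a $Y$ exists in $|L^D|$ for every sufficiently large $D$.
\end{theorem}

\begin{theorem}[Prescription Theorem II]\label{T:main2}
Let $1\leq m<n$ and $I:=(0,4m(n+1)/n)$.
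\begin{enumerate}
\item Every finite nondecreasing list in $I$ is the list of the first positive eigenvalues of a full smooth connected complete intersection of dimension $m$ in $\P^n$.
\item The first eigenvalue of every full connected compact complex submanifold of dimension $m$ in $\P^n$ belongs to $I$.
\end{enumerate}
\end{theorem}

For instance, given $0<\Lambda<6$ and $k\geq1$, there is a smooth plane curve of every large degree whose first eigenvalue is $\Lambda$ and has multiplicity exactly $k$.

The dimension of a closed minimal submanifold of a unit sphere is always one of its eigenvalues. For embedded hypersurfaces, Yau conjectured that it is the first one, and Choi and Wang \cite{CW} proved that $\lambda_1$ is at least half the dimension. In codimension two we obtain the following result.

\begin{corollary}\label{C:minimal}
Let $m\geq1$ and $0<\Lambda_1\leq\cdots\leq\Lambda_k<2m+1$. There is a closed connected embedded minimal submanifold of dimension $2m+1$ in $\mathbb S^{2m+3}$ whose eigenvalues in $(0,2m+1)$, with multiplicities, are exactly $\Lambda_1,\ldots,\Lambda_k$.
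\end{corollary}

These results rest on a limit theorem for hypersurfaces. From now on $m:=n-1$, unless otherwise stated. Fix $K\geq1$. The indices $a,b,c$ run over $\{0,\ldots,K\}$.

\begin{definition}\rm
A {\it system of lengths} is a family $\psi=(\psi_{ab})_{a<b}$ of positive numbers. We put $\psi_{ba}:=\psi_{ab}$ and $\ell_a:=\min_{b\neq a}\psi_{ab}$. The system is {\it tame} if
$$\psi_{ab}<\ell_a+\ell_b\qquad\text{for all } a\neq b.$$
It is {\it generic} if the numbers $\psi_{ab}$, $a<b$, are linearly independent over $\Q$.
\end{definition}

Tameness is an open condition. To $\psi$ we attach the graph Laplacian $M_\psi$ on $\R^{K+1}$ and the operator $\Lc_\psi$ on maps $X\to\R^{K+1}$ given by
$$(M_\psi x)_a:=\sum_{b\neq a}\frac{2m}{\psi_{ab}}(x_a-x_b),\qquad \Lc_\psi:=-\frac mn\Delta_X+M_\psi .$$
The eigenvalues $\lambda_j(\Lc_\psi)$, $j\geq0$, are the sums of a number $\frac mn\lambda_i(X)$ and an eigenvalue of $M_\psi$.

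\begin{theorem}[Limit Theorem]\label{T:limit}
Let $\psi^0$ be tame and generic. There are a closed ball $\B$ centered at $\psi^0$ and, for every large $D$, a smooth family $(Y_{D,\psi})_{\psi\in\B}$ of smooth divisors in $|L^D|$ such that, for every $j$,
$$\lim_{D\to\infty}\lambda_j(Y_{D,\psi})=\lambda_j(\Lc_\psi)\qquad\text{uniformly on }\B.$$
\end{theorem}

\subsection{Organization of the article}
Section \ref{S:prep} collects basic estimates and introduces the uniformly transverse sections of Donaldson and Auroux. Section \ref{S:compact} proves a compactness theorem for functions on their zero divisors. In Section \ref{S:smooth} we combine $K+1$ such divisors into a smooth hypersurface, by an argument in the style of Viro's patchworking \cite{Vi}. Section \ref{S:necks} computes the flux through its necks by integral formulas of Lelong--Jensen type. Theorem \ref{T:limit} is proved in Section \ref{S:limit}. The other results are deduced in Section \ref{S:proofs}, by Colin de Verdi\`ere's stability argument. The appendix derives the transversality statement that we need from Auroux's theorem.

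\section{Preparatory results}\label{S:prep}

\subsection{Notation}
Throughout, $d$ is a large integer. The constants $C>0$ and $c_0>0$ do not depend on $d$ and may change from line to line. A quantity is {\it negligible} if it is $O(d^{-A})$ for every $A$.

Let $\mu$ be the volume measure of $X$, normalized to mass $1$. A divisor in $|L^D|$ has volume $Dv$, where $v$ depends only on $(X,L)$. On every hypersurface we use the measure
$$\nu:=\frac{\Vol}{d\,v},$$
and $\|\cdot\|_p$ is the $L^p$ norm for $\nu$, or for $\mu$ on $X$. The symbol $\nabla$ stands for the gradient of a function along the manifold under consideration, and for the Chern connection on sections.

On a complex hypersurface $Y$ we have
\begin{equation}\label{e:laplace}
(\Delta_Yf)\,\omega^m=2m\,i\partial\dbar f\wedge\omega^{m-1}.
\end{equation}
In particular $|\Delta_Yf|\leq C|\partial\dbar f|$ if $f$ is smooth on $X$. Moreover, for $G\in H^0(X,L^D)$,
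\begin{equation}\label{e:log}
\Delta_Y\log|G|=-2mD\qquad\text{on } Y\cap\{G\neq0\}.
\end{equation}

\subsection{Monotonicity}

\begin{lemma}\label{L:monotone}
Let $Y\in|L^D|$ be smooth.
\begin{enumerate}
\item For $t\leq1$, a ball of radius $t$ in $X$ meets $Y$ in a set of volume at most $CDt^{2m}$.
\item If $-\Delta_Yf=\lambda f$ and $\lambda\leq\Lambda$, then $\|f\|_\infty\leq C_\Lambda\sqrt d\,\|f\|_2$.
\end{enumerate}
The constants do not depend on $Y$ or $D$.
\end{lemma}

\begin{proof}
Embed $X$ isometrically in a Euclidean space. Since $Y$ is minimal in $X$, its Euclidean mean curvature is bounded in terms of $X$ alone. We use the monotonicity formula underlying the mean value inequality of Michael--Simon \cite{MS}: if $w\geq0$ and $\Delta_Yw\geq-Aw$, then
$$t\mapsto e^{Ct}t^{-2m}\int_{Y\cap B(x,t)}w\,d\Vol$$
is nondecreasing on $(0,1]$, where $C=C(X,A)$ and the balls are Euclidean. Take $w=1$ for assertion (1) and $w=f^2$ for assertion (2).
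\end{proof}

\subsection{Uniformly transverse sections}
The next statement is a form of the transversality theorem of Donaldson \cite{Do} and Auroux \cite{Au}; see Appendix \ref{A:trans}.

\begin{proposition}\label{P:trans}
Given integers $r_1,\ldots,r_N$, there are $\eta>0$ and, for all large $d$, sections $\sigma_j\in H^0(X,L^{d+r_j})$ with $|\sigma_j|\leq1$ and the following property. If $J\subset\{1,\ldots,N\}$ and $|\sigma_j(x)|\leq\eta$ for all $j\in J$, then the linear map $(\nabla\sigma_j(x))_{j\in J}$ has a right inverse of norm at most $\eta^{-1}d^{-1/2}$.
\end{proposition}

In particular, at most $n$ of these sections vanish at any point. In the rescaled metric $d\cdot g$, all derivatives of the $\sigma_j$ are uniformly bounded, by Cauchy's estimates. So near a point $x$ as in the proposition, on a ball of fixed rescaled radius, the $\sigma_j$ with $j\in J$ are part of a coordinate system with uniform bounds.

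It follows that, for small $t$, the set $\{|\sigma_j|\leq t,\ j\in J\}$ is covered by $Cd^nt^{-2(n-|J|)}$ balls of radius $t$. By Lemma \ref{L:monotone}, every smooth divisor $Y$ of degree $O(d)$ satisfies
\begin{equation}\label{e:tube}
\nu\big(Y\cap\{|\sigma_j|\leq t,\ j\in J\}\big)\leq Cd^n\,t^{2|J|-2}.
\end{equation}

\section{Compactness on a transverse divisor}\label{S:compact}

Let $s$ be one of the sections of Proposition \ref{P:trans}, of degree $d'$, and let $Z:=\{s=0\}$. In the rescaled metric, $Z$ has bounded geometry and a tubular neighborhood of fixed radius.

Transversality gives $\mu\{|s|<t\}\leq Ct^2$, so $d^{-1}\log|s|\to0$ in $L^1$. By the Poincar\'e--Lelong formula, $d^{-1}[Z]\to\omega/\pi$. Together with \eqref{e:laplace}, this gives, for smooth functions $\varphi,\varphi'$ on $X$,
\begin{equation}\label{e:equi}
\int_Z\varphi\,d\nu\to\int_X\varphi\,d\mu,\qquad
\int_Z\varphi'\Delta_Z\varphi\,d\nu\to\frac mn\int_X\varphi'\Delta_X\varphi\,d\mu .
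\end{equation}
In particular $\int_Z|\nabla\varphi|^2d\nu\to\frac mn\int_X|\nabla\varphi|^2d\mu$.

In the spirit of Kuwae--Shioya \cite{KS}, we say that functions $h_d\in L^2(Z)$ {\it converge strongly} to $F\in L^2(X)$ if $\|h_d-\varphi\|_2\to\|F-\varphi\|_2$ for every smooth $\varphi$ on $X$. By \eqref{e:equi} and the triangle inequality, it is enough to have
\begin{equation}\label{e:strong}
\limsup\|h_d-\varphi\|_2\leq C\|F-\varphi\|_2\qquad\text{for all smooth }\varphi .
\end{equation}
Strong convergence respects linear combinations and inner products.

\begin{proposition}\label{P:rellich}
If $\|h_d\|_2+\|\nabla h_d\|_2\leq C$, then a subsequence of $(h_d)$ converges strongly to a function $F\in H^1(X)$.
\end{proposition}

\begin{proof}
We make quantitative the classical proof, by Kodaira vanishing, that an ample divisor is connected. In this proof distances and derivatives are measured in the metric $d\cdot g$, while the measures remain $\mu$ and $\nu$. Thus $\|\nabla h_d\|_2\leq Cd^{-1/2}$.

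\smallskip\noindent{\bf Step 1:} {\it An extension operator.}
Let $V_t$ be the tube of radius $t$ around $Z$. For a fixed small $t_0$, the nearest point projection $\mathrm{pr}:V_{t_0}\to Z$ has bounded differential. On $V_{t_0}$, the measure $\mu$ is comparable to the product of $\nu$ with the area of the normal discs, and $|s|$ is comparable to the distance to $Z$. Outside $V_{t_0/2}$ we have $|s|\geq c_0$. Choose a cutoff $\chi$ with bounded derivatives, supported in $V_{t_0}$ and equal to $1$ on $V_{t_0/2}$.

For $h\in H^1(Z)$ put $\tilde h:=h\circ\mathrm{pr}$ and $\theta:=\tilde h\,\dbar\chi/s$. This is a $(0,1)$-form with values in $L^{-d'}$, and
$$\|\theta\|_2\leq C\|h\|_2,\qquad \|\dbar\theta\|_2\leq C\|\nabla h\|_2 .$$
On $(0,q)$-forms with values in $L^{-d'}$, the curvature term of the Bochner--Kodaira--Nakano identity \cite[Ch.~VII]{De} is the scalar $2(n-q)d'/d$. As $n\geq2$, sections $\beta$ and $(0,1)$-forms $\theta'$ therefore satisfy
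\begin{equation}\label{e:BKN}
\|\beta\|_2+\|\nabla\beta\|_2\leq C\|\dbar\beta\|_2,\qquad
\|\theta'\|_2\leq C\big(\|\dbar\theta'\|_2+\|\dbar^*\theta'\|_2\big).
\end{equation}
Write $\theta=\dbar\beta+\theta'$ with $\dbar^*\theta'=0$, and define the function $Eh:=\chi\tilde h-s\beta$ on $X$. The operator $E$ is linear and $\dbar(Eh)=\chi\dbar\tilde h+s\theta'$. By \eqref{e:BKN},
\begin{equation}\label{e:ext}
\|\beta\|_2+\|\nabla\beta\|_2+\|Eh\|_2\leq C\|h\|_2,\qquad \|\dbar(Eh)\|_2\leq C\|\nabla h\|_2 .
\end{equation}

\smallskip\noindent{\bf Step 2:} {\it We have $\|h\|_2\leq C\|Eh\|_2$.}
The embedding $H^1\subset L^4$ on the normal discs and H\"older's inequality give $\|\beta\|_{L^2(V_t)}\leq Ct^{1/2}\|h\|_2$. For $t\leq t_0/2$ we have $\tilde h=Eh+s\beta$ on $V_t$. Hence
$$c_0t\|h\|_2\leq\|\tilde h\|_{L^2(V_t)}\leq\|Eh\|_2+Ct^{3/2}\|h\|_2 .$$
It suffices to fix $t$ small enough.

\smallskip\noindent{\bf Step 3:} {\it If $\varphi$ is smooth on $X$, then $E(\varphi|_Z)\to\varphi$ in $L^2$.}
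Take $h=\varphi|_Z$ and put $\beta_0:=(\chi-1)\varphi/s$. Then $\dbar\beta_0=\theta+O(d^{-1/2})$. Since $\dbar\beta$ is the orthogonal projection of $\theta$ on the range of $\dbar$, \eqref{e:BKN} gives $\|\beta-\beta_0\|_2=O(d^{-1/2})$. Finally $\chi\tilde h-s\beta_0=\varphi+O(d^{-1/2})$.

\smallskip\noindent{\bf Step 4:} {\it End of the proof.}
On a compact K\"ahler manifold, $\partial F$ and $\dbar F$ have the same $L^2$ norm. By \eqref{e:ext}, the functions $Eh_d$ are thus bounded in $H^1(X)$ for the original metric. A subsequence converges in $L^2$ to some $F\in H^1(X)$. Step 2 applied to $h_d-\varphi|_Z$ and Step 3 give \eqref{e:strong}. If the $h_d$ are real, \eqref{e:strong} for complex $\varphi$ shows that $F$ is real.
\end{proof}

We return to the original metric. We shall need to cut small holes in $Z$, which produces errors in $L^p$ for $p<2$.

\begin{corollary}\label{C:rellich}
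Let $p:=2m/(m+1)$. Let $h_d$ be real Lipschitz functions on $Z$ with $\nabla h_d=\alpha_d+\gamma_d$, where $\|h_d\|_2+\|\alpha_d\|_2\leq C$ and $\|\gamma_d\|_p$ is negligible. Along a subsequence, $h_d$ converges strongly to some $F\in H^1(X)$, and
$$\liminf\|\alpha_d\|_2^2\geq\frac mn\|\nabla F\|_2^2 .$$
\end{corollary}

\begin{proof}
Cover $Z$ by $O(d^n)$ intrinsic balls $B_i$ of radius $c_0d^{-1/2}$ with bounded overlap. Take a subordinate partition of unity $(\chi_i)$ with $|\nabla\chi_i|\leq C\sqrt d$. Let $h_{d,i}$ be the mean of $h_d$ on $B_i$. The Sobolev--Poincar\'e inequality from $W^{1,p}$ to $L^2$, in real dimension $2m$, gives
$$\|h_d-h_{d,i}\|_{L^2(B_i)}\leq Cd^{-1/2}\|\alpha_d\|_{L^2(B_i)}+d^C\|\gamma_d\|_{p}.$$
Put $\bar h_d:=\sum\chi_ih_{d,i}$, so that $\nabla\bar h_d=\sum(h_{d,i}-h_d)\nabla\chi_i$. Then $\|h_d-\bar h_d\|_2\to0$ and $\|\nabla\bar h_d\|_2\leq C$. Proposition \ref{P:rellich} provides $F$.

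For smooth $\varphi$ on $X$, the functions $\Delta_Z\varphi$ are uniformly bounded. Strong convergence and \eqref{e:equi} yield
$$\int_Z\langle\alpha_d,\nabla\varphi\rangle\,d\nu=-\int_Zh_d\Delta_Z\varphi\,d\nu+o(1)\to\frac mn\int_X\langle\nabla F,\nabla\varphi\rangle\,d\mu .$$
Now use $|\alpha_d|^2\geq2\langle\alpha_d,\nabla\varphi\rangle-|\nabla\varphi|^2$ and let $\varphi\to F$ in $H^1$.
\end{proof}

\section{A family of smooth hypersurfaces}\label{S:smooth}

Fix a tame generic system $\psi^0$. Write $D=(K+1)d+r$ with $0\leq r\leq K$. We may treat each value of $r$ separately. Put $d_0:=d+r$ and $d_a:=d$ for $a\geq1$. Proposition \ref{P:trans} provides a family $(\sigma_j)$ consisting of sections
$$G_a,\ U_{0,a},\ldots,U_{n,a}\in H^0(X,L^{d_a}),\qquad 0\leq a\leq K.$$
Choose numbers $\xi_0,\ldots,\xi_n>2+\max\psi^0_{ab}$ such that the $\xi_i$ and the $\psi^0_{ab}$ together are linearly independent over $\Q$. Define $Y=Y_{D,\psi}$ as the zero divisor of
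\begin{equation}\label{e:P}
P:=\prod_aG_a-\sum_{a<b}e^{-d\psi_{ab}}\,U_{0,a}U_{0,b}\prod_{c\neq a,b}G_c-\sum_{i=0}^ne^{-d\xi_i}\prod_aU_{i,a}.
\end{equation}
The first sum creates the necks. The second is needed only for smoothness.

\begin{proposition}\label{P:smooth}
If $\B$ is a small enough closed ball centered at $\psi^0$ and $d$ is large, then $P$ and $\nabla P$ have no common zero, for any $\psi\in\B$.
\end{proposition}

\begin{proof}
Number the terms of \eqref{e:P} as $P=\sum_lP_l$, where
$$P_l=\pm e^{-dw_l}\prod_j\sigma_j^{\alpha_{lj}},\qquad\alpha_{lj}\in\{0,1\}.$$
The weights $w_l$ are $0$, the $\psi_{ab}$ and the $\xi_i$.

Consider all pairs of index sets $(\mathcal A,J)$ for which the vectors $(1,(\alpha_{lj})_{j\in J})$, $l\in\mathcal A$, are linearly dependent. For each pair fix a nontrivial integer relation $(k_l)_{l\in\mathcal A}$ among these vectors. Since $\sum k_l=0$, at least two of the $k_l$ are nonzero. So $\sum k_lw_l\neq0$ at $\psi^0$. There are finitely many pairs, and we choose $\B$ so that all these sums stay away from $0$ on $\B$.

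Suppose that $P$ and $\nabla P$ vanish at points $x_d$, for parameters in $\B$ and a sequence $d\to\infty$. At most $n$ sections vanish at $x_d$, so one of the last $n+1$ terms of \eqref{e:P} is nonzero there. After passing to a subsequence, we may assume the following.
\begin{itemize}
\item A fixed term $P_{l_0}$ has the largest norm at $x_d$, and the limits $z_l:=\lim P_l(x_d)/P_{l_0}(x_d)$ exist.
\item The norms $|\sigma_j(x_d)|$ tend to $0$ for $j$ in some set $J$, and are bounded away from $0$ for $j\notin J$.
\end{itemize}
For $j\in J$, transversality gives a tangent vector $v_j$ at $x_d$ with $\nabla_{v_j}\sigma_i=\delta_{ij}\sigma_j$ for $i\in J$, and with $|v_j|\leq C|\sigma_j|d^{-1/2}$. For $i\notin J$ we get $|\nabla_{v_j}\sigma_i|=o(|\sigma_i|)$. Hence $\nabla_{v_j}P_l=(\alpha_{lj}+o(1))P_l$ at $x_d$. The equations $P=0$ and $\nabla_{v_j}P=0$ give
$$\sum_lz_l=0,\qquad\sum_lz_l\alpha_{lj}=0\quad(j\in J).$$
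So $\mathcal A:=\{l:z_l\neq0\}$ and $J$ form one of the pairs above. Let $(k_l)$ be its relation.

The terms indexed by $\mathcal A$ have comparable norms and $\sum k_l=0$, so $\sum k_l\log|P_l(x_d)|=O(1)$. On the other hand, the factors $\sigma_j$ with $j\in J$ cancel in this sum, which therefore equals $-d\sum k_lw_l+O(1)$. This contradicts the choice of $\B$.
\end{proof}

We shrink $\B$ and fix $\delta>0$ so that, on $\B$,
\begin{equation}\label{e:delta}
\ell_a+\ell_b-\psi_{ab}\geq5\delta,\qquad \xi_i\geq\psi_{ab}+1 .
\end{equation}
Since $\psi_{ab}\geq\ell_b$, we also have $\ell_a\geq5\delta$. All estimates below are uniform in $\psi\in\B$.

\section{Sheets, necks and flux formulas}\label{S:necks}

\subsection{Decomposition of the hypersurface}
Put
$$\eps:=\frac{(\log d)^2}{d},\qquad\rho:=e^{-d\eps},\qquad u_a:=-\frac1d\log|G_a|\in[0,\infty].$$
Every positive power of $\rho$ is negligible, and $\eps\sqrt d\to0$. A section $\sigma_j$ is called {\it small} at $x$ if $|\sigma_j(x)|<\rho$. By \eqref{e:P}, some $G_a$ is small at each point of $Y$. We divide $Y$ into the following disjoint sets:
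\begin{itemize}
\item the {\it sheets} $S_a$, where $G_a$ is the only small section among $G_0,\ldots,G_K$;
\item the {\it necks} $N_{ab}=N_{ba}$, where $G_a$ and $G_b$ are the only small sections among all the $\sigma_j$;
\item the remainder $W$, where at least two of the $G_a$, and at least three of the $\sigma_j$, are small.
\end{itemize}
By \eqref{e:tube}, the necks and $W$ have negligible measure. Let $Z_a:=\{G_a=0\}$, and let $Z_a^\circ$ be its open subset where $|G_c|>2\rho$ for all $c\neq a$.

\begin{lemma}\label{L:sheet}
On $S_a$ we have $u_a\geq\ell_a-C\eps$ and $u_c\leq\eps$ for $c\neq a$. There is an embedding $\iota_a:Z_a^\circ\to S_a$ at $\mathscr C^1$-distance $O(e^{-c_0d})$ from the inclusion. The sets $Z_a\setminus Z_a^\circ$ and $S_a\setminus\iota_a(Z_a^\circ)$ have negligible measure.
\end{lemma}

\begin{proof}
Work in the region where $|G_c|>\rho/2$ for all $c\neq a$. Division by $\prod_{c\neq a}G_c$ turns the equation of $Y$ into $(1-R)G_a=A$. Here $R=O(e^{-c_0d})$ and $A=O(e^{-d(\ell_a-C\eps)})$, together with two derivatives. This gives the bound on $u_a$. The bound on $u_c$ holds by definition.

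By transversality and the implicit function theorem, $Y$ is in this region a normal graph over $Z_a$ of exponentially small $\mathscr C^1$-norm. This defines $\iota_a$. Its image contains all points of $S_a$ where $|G_c|\geq3\rho$ for every $c\neq a$. The last assertion follows from \eqref{e:tube}, applied to $Y$ and to $Z_a$ with $|J|=2$.
\end{proof}

By \eqref{e:equi}, every smooth function $\varphi$ on $X$ therefore satisfies
\begin{equation}\label{e:sheet}
\int_{S_a}\varphi\,d\nu\to\int_X\varphi\,d\mu,\qquad\int_{S_a}|\nabla\varphi|^2d\nu\to\frac mn\int_X|\nabla\varphi|^2d\mu .
\end{equation}

\begin{lemma}\label{L:neck}
The following assertions hold on $N_{ab}$.
\begin{enumerate}
\item If $u_b\leq\ell_b-\delta$, then $u_a\geq\min(\ell_a,\psi_{ab}-u_b)-C\eps$.
\item If $\psi_{ab}-\ell_a+\delta\leq u_b\leq\ell_b-\delta$, then
$$u_a+u_b=\psi_{ab}+O(\eps),\qquad|\nabla u_a+\nabla u_b|\leq e^{-c_0d}|\nabla u_b|+\rho^{-1}.$$
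\end{enumerate}
\end{lemma}

\begin{proof}
Near a point of $N_{ab}$, divide \eqref{e:P} by $\prod_{c\neq a,b}G_c$. With $Q:=e^{-d\psi_{ab}}U_{0,a}U_{0,b}$, the equation of $Y$ becomes
$$(1-R)G_aG_b=A_aG_b+A_bG_a+(1+R')Q,\qquad A_a:=\sum_{c\neq a,b}e^{-d\psi_{ac}}\frac{U_{0,a}U_{0,c}}{G_c},$$
where $A_b$ is defined in the same way. The function $R$ comes from the pairs disjoint from $\{a,b\}$, and $R'$ comes from the last sum in \eqref{e:P}. Both are $O(e^{-c_0d})$ together with their derivatives. Moreover
$$|A_a|+|\nabla A_a|\leq e^{-d(\ell_a-C\eps)},\qquad e^{-d(\psi_{ab}+2\eps)}\leq|Q|\leq e^{-d\psi_{ab}},$$
and similarly for $A_b$. Where $G_b\neq0$, we rewrite the equation as
\begin{equation}\label{e:neck}
G_aG_b\Big(1-R-\frac{A_b}{G_b}\Big)=Q\Big(1+R'+\frac{A_aG_b}{Q}\Big).
\end{equation}
If $u_b\leq\ell_b-\delta$, then $A_b/G_b$ is exponentially small. So $|G_a|\leq2|Q|/|G_b|+2|A_a|$, which is assertion (1).

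In the range of assertion (2), $A_aG_b/Q$ is exponentially small as well. The derivatives along $Y$ of both quotients are at most $e^{-c_0d}(1+|\nabla u_b|)$. Take the logarithm of the norm in \eqref{e:neck} and differentiate along $Y$. Since $|\nabla\log|Q||\leq C\sqrt d/\rho$, assertion (2) follows.
\end{proof}

\subsection{Energy of the logarithmic potentials}
The next lemma spares us any description of $Y$ inside $W$.

\begin{lemma}\label{L:flux}
\begin{enumerate}
\item For every $t>0$ we have $\int_{\{u_a\leq t\}}|\nabla u_a|^2d\nu\leq Ct$.
\item For fixed $t$, the integral $\int_{W\cap\{u_a\leq t\}}|\nabla u_a|^2d\nu$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The Lipschitz function $w:=\max(t-u_a,0)$ vanishes near the zeros of $G_a$. Elsewhere $\Delta_Yu_a=2md_a/d$, by \eqref{e:log}. Integration by parts gives the Lelong--Jensen identity
$$\int_{\{u_a\leq t\}}|\nabla u_a|^2d\nu=\frac{2md_a}{d}\int_Yw\,d\nu ,$$
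and assertion (1) follows.

For a set $J$ of three indices, put $\vartheta:=\chi\big(\rho^{-2}\sum_{j\in J}|\sigma_j|^2\big)$. Here $\chi\geq0$ is a cutoff equal to $1$ on $[0,3]$ and to $0$ on $[4,\infty)$. By \eqref{e:laplace}, $|\Delta_Y\vartheta|\leq Cd\rho^{-2}$. By \eqref{e:tube}, the support of $\vartheta$ in $Y$ has measure at most $Cd^n\rho^4$. Since $\Delta_Y(w^2)\geq2|\nabla w|^2-C$, we get
$$\int_Y\vartheta|\nabla w|^2d\nu\leq C\int_Y(|\Delta_Y\vartheta|+\vartheta)\,d\nu\leq Cd^{n+1}\rho^2 .$$
The sets $\{\vartheta=1\}$ cover $W$ as $J$ varies. This proves assertion (2).
\end{proof}

\subsection{The flux through a neck}
Fix a smooth function $q:\R\to[0,1]$ with $q(t)+q(-t)=1$ and $q(t)=1$ for $t\leq-1/2$. For $a\neq b$ put
$$t_{ab}:=\frac{\psi_{ab}-\ell_a+\ell_b}{2},\qquad q_{ab}(t):=q\Big(\frac{t-t_{ab}}{\delta}\Big).$$
By \eqref{e:delta},
\begin{equation}\label{e:q}
\begin{gathered}
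q_{ab}(t)=1\ \text{ for } t\leq\psi_{ab}-\ell_a+2\delta,\qquad q_{ab}(t)=0\ \text{ for } t\geq\ell_b-2\delta,\\
q_{ab}(t)+q_{ba}(\psi_{ab}-t)=1 .
\end{gathered}
\end{equation}
Let $0<\tau\leq\delta/2$. Take a smooth function $p:\R\to[0,1]$ with $p=0$ on $(-\infty,\tau]$, $p=1$ on $[2\tau,\infty)$ and $|p'|\leq2/\tau$. Put $p_a:=p(u_a)$. Define on $Y$
\begin{align*}
T_{ab}&:=\int_0^{u_b}q_{ab}(t)\,dt+\int_{u_a}^\infty q_{ba}(t)\,dt,\\
\Theta_{ab}&:=p_a\,q_{ab}(u_b)\nabla u_b-p_b\,q_{ba}(u_a)\nabla u_a .
\end{align*}
Both are smooth on $Y$. We have $\Theta_{ba}=-\Theta_{ab}$ and $T_{ab}+T_{ba}=\psi_{ab}$. By Lemma \ref{L:sheet}, $T_{ab}=O(\eps)$ on $S_a$ and $T_{ab}=\psi_{ab}+O(\eps)$ on $S_b$. Thus $T_{ab}$ is a coordinate along the neck.

\begin{proposition}\label{P:flux}
For fixed $\tau$, the following assertions hold.
\begin{enumerate}
\item $\|\Theta_{ab}\|_2+\|\nabla T_{ab}\|_2\leq C$. Moreover $\Theta_{ab}=\nabla T_{ab}$ on $N_{ab}$, and $\int_{Y\setminus N_{ab}}|\Theta_{ab}|^2d\nu=O(\eps)$.
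\item For every smooth function $f$ on $Y$,
$$\int_Y\langle\nabla f,\Theta_{ab}\rangle\,d\nu=2m\Big(\int_{S_b}f\,d\nu-\int_{S_a}f\,d\nu\Big)+O(\eps\|f\|_\infty).$$
\item For every smooth function $\varphi$ on $X$,
$$\int_Y\varphi|\Theta_{ab}|^2d\nu=2m\psi_{ab}\int_X\varphi\,d\mu+o(1).$$
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of assertion (1)]
The $L^2$ bounds follow from Lemma \ref{L:flux}. At a point of $N_{ab}$ with $u_b\leq\ell_b-2\delta$, Lemma \ref{L:neck} gives $u_a\geq2\delta-C\eps>2\tau$. Hence
\begin{equation}\label{e:pa}
p_a=1\ \text{ and }\ p'(u_a)=0\qquad\text{on } N_{ab}\cap\{u_b\leq\ell_b-2\delta\}.
\end{equation}
By this and the symmetric statement, $\Theta_{ab}=\nabla T_{ab}$ on $N_{ab}$.

At a point outside $N_{ab}\cup W$ where $p_a\neq0$, the section $G_b$ is not small, so $u_b\leq\eps$. The same holds with $a$ and $b$ exchanged. The last estimate now follows from both parts of Lemma \ref{L:flux}.
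\end{proof}

\begin{proof}[Proof of assertion (2)]
It suffices to show that $\Div\Theta_{ab}=2m(\ind_{S_a}-\ind_{S_b})+O(\eps)$ in $L^1$. The divergence of the first half of $\Theta_{ab}$ is
\begin{equation}\label{e:div}
\frac{2md_b}{d}\,p_aq_{ab}(u_b)+p'(u_a)q_{ab}(u_b)\langle\nabla u_a,\nabla u_b\rangle+p_aq_{ab}'(u_b)|\nabla u_b|^2 .
\end{equation}
By Lemma \ref{L:sheet}, the first term is $2m\ind_{S_a}+O(1/d)$ in $L^1$. The other two terms vanish on the sheets. By Lemma \ref{L:flux}, they are negligible in $L^1(W)$. It remains to examine them on the necks.

By \eqref{e:pa}, the second term can be nonzero only on necks $N_{ac}$ with $c\neq b$, at points where $\tau\leq u_a\leq2\tau$. There $|\nabla u_b|\leq\rho^{-1}$, and $u_c\geq\tau$ by Lemma \ref{L:neck}. By \eqref{e:tube}, the set $\{u_a\geq\tau,\ u_c\geq\tau\}$ has exponentially small measure. The Cauchy--Schwarz inequality and Lemma \ref{L:flux} show that this term is negligible in $L^1$.

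The third term of \eqref{e:div} and its counterpart from the second half of $\Theta_{ab}$ combine into
\begin{equation}\label{e:cancel}
p_aq_{ab}'(u_b)|\nabla u_b|^2-p_bq_{ba}'(u_a)|\nabla u_a|^2 .
\end{equation}
Among the necks, only $N_{ab}$ contributes. Let $N'\subset N_{ab}$ be the set where one of the two summands is nonzero. By \eqref{e:q}, Lemma \ref{L:neck}\,(2) or its symmetric version applies at each point of $N'$, and gives $u_a+u_b=\psi_{ab}+O(\eps)$. Then both versions apply, and $2\tau<u_a,u_b\leq C$ on $N'$. So $p_a=p_b=1$ on $N'$, and $N'$ has exponentially small measure. By Lemmas \ref{L:neck} and \ref{L:flux}, $\nabla u_a+\nabla u_b$ is negligible in $L^2(N')$. Finally, on $N'$,
$$q_{ba}'(u_a)=q_{ab}'(\psi_{ab}-u_a)=q_{ab}'(u_b)+O(\eps).$$
Since $\int_{N'}|\nabla u_b|^2d\nu\leq C$, the expression \eqref{e:cancel} is $O(\eps)$ in $L^1$.
\end{proof}

\begin{proof}[Proof of assertion (3)]
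Apply assertion (2) to $f=\varphi T_{ab}$. By \eqref{e:sheet}, the right-hand side is $2m\psi_{ab}\int\varphi\,d\mu+o(1)$. By assertion (1), and because $\nu(N_{ab})\to0$, both $\Theta_{ab}$ and $\langle\nabla T_{ab},\Theta_{ab}\rangle-|\Theta_{ab}|^2$ tend to $0$ in $L^1$. So the left-hand side is $\int\varphi|\Theta_{ab}|^2d\nu+o(1)$.
\end{proof}

\section{Convergence of the spectrum}\label{S:limit}

In this section $Y$ is defined by parameters $\psi(d)\in\B$ which converge to some $\psi\in\B$. The quadratic form of $\Lc_\psi$, on maps $F=(F_0,\ldots,F_K)$, is
$$\Ec(F):=\frac mn\sum_a\|\nabla F_a\|_2^2+\sum_{a<b}\frac{2m}{\psi_{ab}}\|F_a-F_b\|_2^2 .$$
For functions $f_d$ on $Y$ with $\|f_d\|_\infty\leq C\sqrt d$, we write $f_d\to F$ if
$$\|f_d-\varphi\|_{L^2(S_a)}\to\|F_a-\varphi\|_2\qquad\text{for all $a$ and all smooth $\varphi$ on $X$}.$$
The complement of the sheets has negligible measure. So this convergence respects linear combinations and the inner products of $L^2(Y)$ and $L^2(X)^{K+1}$.

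\begin{proposition}\label{P:liminf}
Let $f_d$ be smooth real functions on $Y$ with $\|f_d\|_2+\|\nabla f_d\|_2\leq C$ and $\|f_d\|_\infty\leq C\sqrt d$. Along a subsequence, $f_d\to F$ for some $F\in H^1(X)^{K+1}$, and $\liminf\|\nabla f_d\|_2^2\geq\Ec(F)$.
\end{proposition}

\begin{proof}
Take a cutoff $\chi_a:Z_a\to[0,1]$ with compact support in $Z_a^\circ$, equal to $1$ where $|G_c|\geq4\rho$ for all $c\neq a$, and with $|\nabla\chi_a|\leq C\sqrt d/\rho$. Put
$$h_d:=\chi_a\cdot(f_d\circ\iota_a),\qquad\alpha_d:=\chi_a\nabla(f_d\circ\iota_a),\qquad\gamma_d:=(f_d\circ\iota_a)\nabla\chi_a .$$
For an exponent $1\leq p<2$, \eqref{e:tube} gives $\|\gamma_d\|_p^p\leq d^C\rho^{2-p}$, which is negligible. By Corollary \ref{C:rellich} and Lemma \ref{L:sheet}, we have $f_d\to F$ along a subsequence, and
\begin{equation}\label{e:lowsheet}
\liminf\int_{S_a}|\nabla f_d|^2d\nu\geq\frac mn\|\nabla F_a\|_2^2 .
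\end{equation}

Take $\tau=\delta/2$, and let $\varphi$ be smooth on $X$. The integral $\int f_d\langle\nabla\varphi,\Theta_{ab}\rangle d\nu$ tends to $0$. Indeed $f_d\to0$ in $L^2(N_{ab})$, while $\Theta_{ab}\to0$ in $L^2(Y\setminus N_{ab})$. Apply Proposition \ref{P:flux}\,(2) to $f_d\varphi$. Since $\eps\sqrt d\to0$, we get
$$\int_{N_{ab}}\langle\nabla f_d,\varphi\Theta_{ab}\rangle\,d\nu\to2m\int_X\varphi(F_b-F_a)\,d\mu .$$
We have $|\nabla f_d|^2\geq2\langle\nabla f_d,\varphi\Theta_{ab}\rangle-\varphi^2|\Theta_{ab}|^2$. So Proposition \ref{P:flux}\,(3) gives
$$\liminf\int_{N_{ab}}|\nabla f_d|^2d\nu\geq4m\int_X\varphi(F_b-F_a)\,d\mu-2m\psi_{ab}\int_X\varphi^2d\mu .$$
As $\varphi\to(F_b-F_a)/\psi_{ab}$ in $L^2$, the right-hand side tends to $2m\|F_a-F_b\|_2^2/\psi_{ab}$. The sheets and necks are disjoint, so these bounds can be added to \eqref{e:lowsheet}.
\end{proof}

For the opposite inequality we use the bounded functions
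$$\zeta_a:=p_a\Big(1-\sum_{b\neq a}p_b\,\frac{T_{ab}}{\psi_{ab}(d)}\Big).$$

\begin{proposition}\label{P:limsup}
Let $F:X\to\R^{K+1}$ be smooth, and put $f_d:=\sum_aF_a\zeta_a$. Then $f_d\to F$ and
$$\limsup\big|\,\|\nabla f_d\|_2^2-\Ec(F)\big|\leq C_F\sqrt\tau,$$
where $C_F$ does not depend on $\tau$.
\end{proposition}

\begin{proof}
The function $\zeta_a$ equals $1$ near $S_a$ and $0$ near the other sheets. So $f_d\to F$, by \eqref{e:sheet}. Write $\psi_{ab}$ for $\psi_{ab}(d)$. We claim that
\begin{equation}\label{e:zeta}
\limsup\Big\|\nabla\zeta_a+\sum_{b\neq a}\frac{\Theta_{ab}}{\psi_{ab}}\Big\|_2^2\leq C\tau,
\end{equation}
with $C$ independent of $\tau$.

The gradient of $\zeta_a$ vanishes on the sheets and on the necks not involving $a$. It is negligible in $L^2(W)$, by Lemma \ref{L:flux}. In view of Proposition \ref{P:flux}\,(1), we need only estimate $V:=\nabla\zeta_a+\nabla T_{ab}/\psi_{ab}$ on $N_{ab}$. Near this neck, $\zeta_a=p_a(1-p_bT_{ab}/\psi_{ab})$. There are three cases.
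\begin{itemize}
\item If $u_a>2\tau$ and $u_b>2\tau$, then $V=0$.
\item If $u_b\leq2\tau$, then $u_a>\ell_a-2\delta$ by Lemma \ref{L:neck}. Near the point, $T_{ab}=u_b$ and $\zeta_a=1-u_bp(u_b)/\psi_{ab}$. Hence $|V|\leq C|\nabla u_b|$.
\item If $u_a\leq2\tau$, then likewise $T_{ab}=\psi_{ab}-u_a$ and $\zeta_a=u_ap(u_a)/\psi_{ab}$. Hence $|V|\leq C|\nabla u_a|$.
\end{itemize}
The constants do not depend on $\tau$, because $|(tp(t))'|\leq5$. Lemma \ref{L:flux}\,(1) now gives \eqref{e:zeta}.

Up to an error of $L^2$ norm at most $C_F\sqrt\tau+o(1)$, we thus have
$$\nabla f_d=\sum_a\ind_{S_a}\nabla F_a+\sum_{a<b}\ind_{N_{ab}}\frac{F_b-F_a}{\psi_{ab}}\,\Theta_{ab}.$$
These terms live on disjoint sets. The result follows from \eqref{e:sheet} and Proposition \ref{P:flux}\,(3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:limit}]
The divisors are smooth by Proposition \ref{P:smooth}. As $\B$ is compact, it suffices to prove convergence along sequences $\psi(d)\to\psi$.

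Apply Proposition \ref{P:limsup} on the span of the first $j+1$ eigenfunctions of $\Lc_\psi$. The min-max principle gives $\limsup\lambda_j(Y)\leq\lambda_j(\Lc_\psi)+C\sqrt\tau$, and $\tau$ is arbitrarily small.

Conversely, let $f_d^0,\ldots,f_d^j$ be orthonormal eigenfunctions for $\lambda_0(Y),\ldots,\lambda_j(Y)$. Their eigenvalues are bounded. By Lemma \ref{L:monotone}, Proposition \ref{P:liminf} applies to them and to their linear combinations. Along a subsequence realizing $\liminf\lambda_j(Y)$, they converge to an orthonormal family $F^0,\ldots,F^j$. On its span, $\Ec(F)\leq\liminf\lambda_j(Y)\,\|F\|_2^2$. Hence $\lambda_j(\Lc_\psi)\leq\liminf\lambda_j(Y)$.
\end{proof}

The proof also gives $\Ec(F^i)\leq\lambda_i(\Lc_\psi)$ for each $i$. Since the $F^i$ are orthonormal, induction on $i$ shows that
\begin{equation}\label{e:eigen}
\Lc_\psi F^i=\lambda_i(\Lc_\psi)F^i .
\end{equation}

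\section{Proof of the main theorems and concluding remarks}\label{S:proofs}

\subsection{Choice of the lengths}
Let $H\subset\R^{K+1}$ be the hyperplane $\sum x_a=0$. We extend symmetric endomorphisms $M$ of $H$ by zero on $H^\perp$. The numbers $\kappa_{ab}:=-M_{ab}$, $a<b$, are then linear coordinates on $\operatorname{Sym}(H)$. So $\psi\mapsto M_\psi$ is a homeomorphism onto the open set where all $\kappa_{ab}$ are positive.

\begin{lemma}\label{L:graph}
Let $k\geq1$, $0<\Lambda_1\leq\cdots\leq\Lambda_k<\Lambda$ and $K:=k+1$. There is a tame generic system $\psi^0$ such that the eigenvalues of $M_{\psi^0}$ on $H$ are $\Lambda_1,\ldots,\Lambda_k$ and one further number in $(\Lambda_k,\Lambda)$.
\end{lemma}

\begin{proof}
{\bf Step 1:} {\it A tame system.}
Choose $\Lambda_K\in(\Lambda_k,\Lambda)$ and put $\Lambda_0:=0$. Let $E_j$ be the orthogonal projection of $\R^{K+1}$ which replaces $x_j,\ldots,x_K$ by their mean. The ranges of $E_0,\ldots,E_K$ form a complete flag. Hence
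$$M^*:=\sum_{j=0}^{K-1}(\Lambda_{j+1}-\Lambda_j)(\mathrm{Id}-E_j)$$
has eigenvalues $\Lambda_1,\ldots,\Lambda_K$ on $H$. The last one has eigenvector $v:=(0,\ldots,0,1,-1)/\sqrt2$. For $a<b$,
$$\kappa_{ab}=\sum_{j\leq a}\frac{\Lambda_{j+1}-\Lambda_j}{K+1-j}.$$
This is positive, independent of $b$ and nondecreasing in $a$. So the lengths $\psi_{ab}=2m/\kappa_{ab}$ satisfy $\psi_{ab}=\ell_a$ for $a<b$. They form a tame system.

\smallskip\noindent{\bf Step 2:} {\it Genericity.}
For $O\in\mathrm{SO}(H)$ and $t\in\R$, consider $O(M^*+t\,vv^{T})O^{-1}$. Its eigenvalues on $H$ are $\Lambda_1,\ldots,\Lambda_k,\Lambda_K+t$. Its coordinates are
$$\kappa_{ab}(O,t)=\kappa_{ab}(O,0)-t\,(Ov)_a(Ov)_b .$$
For distinct pairs $\{a,b\}$ and $\{a',b'\}$, consider the real analytic function
$$O\mapsto\kappa_{ab}(O,0)\,(Ov)_{a'}(Ov)_{b'}-\kappa_{a'b'}(O,0)\,(Ov)_a(Ov)_b .$$
It does not vanish identically. Indeed, take for $O$ a permutation of the coordinates sending $\{K-1,K\}$ to $\{a',b'\}$. If necessary, precede it by the reflection along $v$, which commutes with $M^*$. The value of the function is then $-\kappa_{ab}(O,0)/2<0$.

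Since $\mathrm{SO}(H)$ is connected, we can fix $O$ close to the identity at which none of these functions vanishes. The affine functions $t\mapsto\kappa_{ab}(O,t)$ are then pairwise nonproportional. Their reciprocals have distinct poles and at most one of them is constant, so they are linearly independent. Each nontrivial rational relation among the numbers $2m/\kappa_{ab}(O,t)$ therefore holds for only finitely many $t$. Any small $t$ outside a countable set gives the required system.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{T:main1}]
{\bf Step 1:} {\it Hypersurfaces.}
Apply Lemma \ref{L:graph} with $\Lambda:=\frac mn\lambda_1(X)$, and then Theorem \ref{T:limit}. Shrink $\B$ so that all eigenvalues of $M_\psi$ are smaller than $\Lambda$ on $\B$. The first $K+1$ eigenfunctions of $\Lc_\psi$ are then the constant maps given by the eigenvectors of $M_\psi$, and $\lambda_{K+1}(\Lc_\psi)=\Lambda$. For large $d$ and all $\psi\in\B$, we deduce that
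$$0<\lambda_1(Y)\leq\lambda_K(Y)<\lambda_{K+1}(Y).$$
In particular $Y$ is connected. For fixed $d$, the span $\mathcal V$ of the eigenfunctions for $\lambda_1(Y),\ldots,\lambda_K(Y)$ depends continuously on $\psi$.

Take $\tau=\delta/2$. Define $\Gamma:\mathcal V\to H$ by projecting the vector $(\int_Yfp_a\,d\nu)_a$ orthogonally on $H$. Let $\psi(d)\to\psi$. By \eqref{e:eigen}, along a subsequence, an orthonormal eigenbasis $(f_d^i)$ of $\mathcal V$ converges to an orthonormal eigenbasis $(F^i)$ of $M_\psi$ in $H$. The corresponding eigenvalues converge, and $\Gamma f_d^i\to F^i$.

Consequently $\Gamma$ is invertible for large $d$ and all $\psi\in\B$. Let $\mathcal U:=\Gamma(\Gamma^*\Gamma)^{-1/2}$ be its isometric part, and put
$$\Phi_d(\psi):=\mathcal U\,(-\Delta_Y|_{\mathcal V})\,\mathcal U^{-1}\in\operatorname{Sym}(H).$$
The map $\Phi_d$ is continuous, and the eigenvalues of $\Phi_d(\psi)$ are $\lambda_1(Y),\ldots,\lambda_K(Y)$. By the preceding paragraph, $\Phi_d(\psi)\to M_\psi$ uniformly on $\B$.

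Choose a closed ball $\B'\subset\operatorname{Sym}(H)$ centered at $M_{\psi^0}$ and contained in the image of $\B$. For large $d$, the continuous map
$$M_\psi\longmapsto M_{\psi^0}+M_\psi-\Phi_d(\psi)$$
sends $\B'$ into itself. By Brouwer's theorem it has a fixed point. There $\Phi_d(\psi)=M_{\psi^0}$, so $\lambda_j(Y_{D,\psi})=\Lambda_j$ for $1\leq j\leq k$. This holds for each residue $r$, hence for every large $D$.

\smallskip\noindent{\bf Step 2:} {\it Higher codimension.}
Now let $m$ be arbitrary, and argue by induction on $n-m$. If $m<n-1$, Step 1 gives a smooth connected divisor $X'\subset X$ with $\lambda_1(X')$ so close to $\frac{n-1}{n}\lambda_1(X)$ that $\Lambda_k<\frac{m}{n-1}\lambda_1(X')$. Apply the induction hypothesis to $(X',L|_{X'})$. The degrees can be taken successively as large as we wish. By Serre's vanishing theorem, the defining sections then extend to $X$.
\end{proof}

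\begin{proof}[Proof of Theorem \ref{T:main2}]
Assertion (1) is Theorem \ref{T:main1} for $X=\P^n$. A smooth complete intersection of hypersurfaces of degrees at least $2$ is full, because its equations generate its ideal.

For assertion (2) we recall the proof of Theorem \ref{T:BLY} and exclude equality. Let $\Pi:=zz^*/|z|^2$, a function on $\P^n$ with values in Hermitian matrices. By \cite{BLY}, there is a projective automorphism $\gamma$ such that $\Pi_0:=\Pi\circ\gamma-\mathrm{Id}/(n+1)$ has mean zero on $Y$. In the Hilbert--Schmidt norm, $|\Pi_0|^2=n/(n+1)$. Moreover $|\nabla\Pi_0|^2\omega^m=4m\,\gamma^*\omega\wedge\omega^{m-1}$, so $|\nabla\Pi_0|^2$ has mean $4m$. This gives the bound.

Equality would force $-\Delta_Y\Pi_0=\lambda_1(Y)\Pi_0$, and the right-hand side is an invertible matrix. Let $z$ be a local holomorphic lift of $\gamma|_Y$. By \eqref{e:laplace}, which holds in any dimension, the range of $\Delta_Y\Pi_0$ lies in the span of $z$ and its $m$ first holomorphic derivatives. Its rank is thus at most $m+1\leq n$, a contradiction.
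\end{proof}

\begin{proof}[Proof of Corollary \ref{C:minimal}]
Put $\Lambda_{k+1}:=2m+1$, which is smaller than $4m(m+2)/(m+1)$. Theorem \ref{T:main2} gives a hypersurface $Y\subset\P^{m+1}$ with first positive eigenvalues $\Lambda_1,\ldots,\Lambda_{k+1}$. Its preimage $\Sigma\subset\mathbb S^{2m+3}$ under the Hopf map is connected and embedded. It is minimal, being the link of a complex cone.

Decompose $L^2(\Sigma)$ under the circle action. The invariant functions contribute the spectrum of $Y$. Functions of weight $j\geq1$ are sections of $\mathcal O(j)|_Y$, on which
$$-\Delta_\Sigma=\nabla^*\nabla+j^2=2\dbar^*\dbar+2mj+j^2\geq2m+1 .$$
Negative weights are treated by complex conjugation. So $\Sigma$ and $Y$ have the same eigenvalues below $2m+1$.
\end{proof}

\subsection{Concluding remarks}
Theorem \ref{T:main2} settles the Problem for lists contained in $I$, and shows that no list of a full submanifold starts outside $I$. It does not treat lists which start in $I$ and then leave it. Such lists are subject to the inequalities of \cite{CY,EHI,Ha}, and we do not know how to describe them. Our proof also gives no effective bound on the degree in terms of the list. For a general $X$, we do not claim that the threshold in Theorem \ref{T:main1} is optimal.

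\appendix
\section{Construction of uniformly transverse sections}\label{A:trans}

We prove Proposition \ref{P:trans}. All norms and volumes refer to the metric $d\cdot g$.

Let $\mathcal F$ be a fixed Hermitian holomorphic vector bundle. Smooth sections $s_d$ of $\mathcal F\otimes L^d$ are {\it asymptotically holomorphic} if $|\nabla^ls_d|\leq C_l$ and $|\nabla^l\dbar s_d|\leq C_ld^{-1/2}$ for all $l\geq0$. They are {\it $\eta$-transverse} if $\nabla s_d$ has a right inverse of norm less than $\eta^{-1}$ wherever $|s_d|\leq\eta$. We use the following case of \cite[Theorem 1.1]{Au}, which extends \cite{Do}.

\begin{theorem}[Donaldson, Auroux]
Given asymptotically holomorphic sections $s_d$ and $\epsilon>0$, there are $\eta>0$ and asymptotically holomorphic sections $s'_d$ which, for all large $d$, are $\eta$-transverse and satisfy $\|s'_d-s_d\|_{\mathscr C^1}<\epsilon$.
\end{theorem}

Start with the zero section of $\bigoplus_jL^{d+r_j}$. For each nonempty $J$ in turn, apply the theorem to the components indexed by $J$. Transversality survives small $\mathscr C^1$ perturbations, with a smaller constant. Choosing each $\epsilon$ small compared with the previous constants, we obtain asymptotically holomorphic sections $s_j$ all of whose subfamilies are uniformly transverse.

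It remains to make them holomorphic, as in \cite{Do}. Let $s=s_j$ and $\mathcal D:=\dbar+\dbar^*$. For large $d$, the Bochner--Kodaira--Nakano identity gives $\mathcal D^2\geq c_0$ on $(0,1)$-forms with values in $L^{d+r_j}$. Solve $\mathcal D^2w=\dbar s$ and put $u:=\dbar^*w$. Then $\dbar w=0$ and $\dbar u=\dbar s$.

For $x\in X$ put $\varpi:=e^{-\epsilon'\dist(x,\cdot)}$, with $\epsilon'>0$ small and fixed. Then
$$\operatorname{Re}\langle\mathcal D^2w,\varpi^2w\rangle=\|\mathcal D(\varpi w)\|^2-\|[\mathcal D,\varpi]w\|^2\geq c_0\big(\|\varpi w\|^2+\|\varpi u\|^2\big).$$
Hence $\|\varpi u\|\leq C\|\varpi\dbar s\|\leq Cd^{-1/2}$, since balls have uniformly polynomial volume growth. Interior estimates for $\dbar$ give $|u(x)|+|\nabla u(x)|\leq Cd^{-1/2}$. So the holomorphic sections $s-u$ retain all the transversality properties. After multiplying them by a small constant and decreasing $\eta$, we obtain Proposition \ref{P:trans}. \qed

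\end{document}
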